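\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\BC}{\mathbb C}\newcommand{\BD}{\mathbb D}\newcommand{\BF}{\mathbb F}
\newcommand{\BH}{\mathbb H}\newcommand{\BQ}{\mathbb Q}\newcommand{\BZ}{\mathbb Z}
\newcommand{\CB}{\mathcal B}\newcommand{\cD}{\mathcal D}\newcommand{\CG}{\mathcal G}
\newcommand{\CL}{\mathcal L}\newcommand{\CO}{\mathcal O}\newcommand{\CP}{\mathcal P}
\newcommand{\CT}{\mathcal T}
\newcommand{\ws}{\mathrm{ws}}\newcommand{\Fil}{\mathrm{Fil}}\newcommand{\End}{\mathrm{End}}
\newcommand{\GL}{\mathrm{GL}}\newcommand{\Sp}{\mathrm{Sp}}\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Spec}{\mathrm{Spec}\,}\newcommand{\unif}{\mathrm{unif}}\newcommand{\Fr}{\mathrm{Fr}}

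\begin{document}

\title{The Andr\'e--Pink and Tate--Voloch problems for isogeny classes of $p$-divisible groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider the $\bar\BZ_p$-points of a Siegel moduli space whose $p$-divisible groups descend, up to isogeny, to a fixed $p$-adic field. If the field is large enough, all CM points are among them. We prove that such points on a subvariety, outside its weakly special locus, have bounded degree over $\BQ_p$. The same holds for those which are $p$-adically close to the subvariety and away from that locus. There is no condition on the Newton polygon. As an application, we bound uniformly the number of points with a given local Galois representation on a Hodge generic subvariety of small dimension.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper compares the algebraic subvarieties of a Siegel moduli space with the fibers of the crystalline period map. It starts from the work of Qiu \cite{Qiu1} on one such fiber, the set of ordinary CM points.

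\subsection{Isogeny classes of $p$-divisible groups}

Let $p$ be any prime, $k=\bar\BF_p$, $W=W(k)$, $L=W[1/p]$, and let $C=\BC_p$ be the completion of $\bar L$. Write $F^\circ$ for the ring of integers of a valued field $F$. Let $X$ be the moduli scheme over $\BZ_p$ of principally polarized abelian schemes of dimension $g$ with full level $N\geq3$, where $p\nmid N$. A point $x$ of $X$ gives an abelian scheme $A_x$.

Fix an isomorphism $C\simeq\BC$. For a closed subvariety $Z\subset X_C$, let $Z^\ws$ be the Zariski closure of the union of the positive dimensional weakly special subvarieties contained in $Z$. It is empty if $Z$ is an irreducible curve which is not weakly special. It differs from $Z$ if $Z$ is irreducible, Hodge generic and of positive codimension.

For $x\in X(C^\circ)$, choose an affine open $U\subset X$ containing $x$, and put
\[
d(x,Z)=\sup\{|h(x)|:\ h\in\CO(U_{C^\circ})\text{ vanishes on }Z\cap U_C\}.
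\]
This does not depend on $U$, and $d(x,\emptyset)=1$.

Let $\CG$ be a $p$-divisible group over the ring of integers of a finite extension of $\BQ_p$ or of $L$. Let $\Sigma_\CG$ be the set of $x\in X(\bar L^\circ)$ such that $A_x[p^\infty]$ and $\CG$ become isogenous over the ring of integers of a finite extension of $L$. No compatibility with polarizations is required. For a finite extension $K/\BQ_p$, let $\Sigma_K$ be the union of the sets $\Sigma_\CG$ for all $\CG$ over $K^\circ$.

The set $\Sigma_K$ contains the isogeny class of every point of $X(K^\circ)$. It is much larger than the union of these classes. For example, $\CG=(\mu_{p^\infty}\times\BQ_p/\BZ_p)^g$ gives all ordinary CM points.

\begin{thm}\label{descent}
Let $Z\subset X_C$ be a closed subvariety and $K/\BQ_p$ a finite extension.

(1) There is a finite extension $K'/\BQ_p$ such that every $x\in\Sigma_K\cap X(\bar\BZ_p)$ lying on $Z\setminus Z^\ws$ is $K'$-rational.

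(2) For every $\epsilon>0$, there are $c>0$ and a finite extension $K'/\BQ_p$ such that every $x\in\Sigma_K\cap X(\bar\BZ_p)$ with $d(x,Z)\leq c$ and $d(x,Z^\ws)\geq\epsilon$ is $K'$-rational.
\end{thm}

We deduce this from a compactness theorem, which also covers points that are transcendental over $\BQ_p$.

\begin{thm}\label{compact}
Let $Z\subset X_C$ be a closed subvariety, and let $\Sigma$ be $\Sigma_K$ or $\Sigma_\CG$.

(1) The set $\Sigma\cap(Z\setminus Z^\ws)$ is a relatively compact subset of $X(F^\circ)$ for some finite extension $F/L$. In particular, it meets only finitely many residue discs.

(2) For every $\epsilon>0$, there is $c>0$ such that the same holds for
\[
\{x\in\Sigma:\ d(x,Z)\leq c,\ d(x,Z^\ws)\geq\epsilon\}.
\]
\end{thm}

For points of bounded ramification, such as the points of a prime-to-$p$ Hecke orbit, we prove more. A sequence of them which approaches $Z$ has a subsequence which approaches a single weakly special subvariety of $Z$; see Proposition \ref{bounded}.

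The $p$-divisible group of a CM point is determined, up to isogeny over a finite extension of $L$, by its $p$-adic CM algebra and CM type \cite[\S3.7]{CCO}. There are finitely many of these. So one set $\Sigma_K$ contains all CM points, and we get the following.

\begin{cor}\label{CM}
Suppose that $Z$ contains no weakly special subvariety of positive dimension. Then there is $c>0$ such that all CM points $x$ with $d(x,Z)\leq c$, ordinary or not, are rational over one finite extension of $\BQ_p$.
\end{cor}

\begin{rmk}
(1) Habegger \cite{Hab} for powers of the modular curve, and Qiu \cite{Qiu1} for Siegel spaces, proved that an ordinary CM point close enough to a subvariety defined over $\bar L$ lies on it. Habegger showed that this fails for supersingular CM points. Corollary \ref{CM} is a substitute which holds for every reduction type. Ordinary CM points are pairwise incongruent modulo $p^2$, so for them relative compactness means finiteness. This recovers their results when $Z^\ws=\emptyset$.

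(2) Moonen \cite{Moo} and Scanlon \cite{Sca} studied Zariski closures of canonical liftings. Buium and Poonen \cite{BP} proved local finiteness theorems for canonical liftings and isogeny classes on modular and Shimura curves. Qiu \cite{Qiu2} studied ordinary Hecke orbits near formal subschemes of the ordinary locus. These are the closest earlier works that we know. Theorem \ref{descent} can also be seen as a counterpart of Raynaud's descent of division points on subvarieties of abelian varieties \cite{Ray}.

(3) One cannot replace compactness by finiteness, since $X(K^\circ)\subset\Sigma_K$. One cannot omit $Z^\ws$, as the canonical liftings in $Z=X_C$ show.
\end{rmk}

\subsubsection{Idea of the proof of Theorem \ref{compact}}
A sequence in $\Sigma$ can fail to be relatively compact in two ways.

First, it may have bounded ramification and take infinitely many values modulo $p^2$. We then interpolate it by families over the Witt vectors of a perfect ring, each with constant crystalline period. Restrict such a family to a perfectoid disc with coordinate $s$. In the period coordinates of a residue disc of $X$, it has the form $u(s)f$, where $f$ is constant and
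\[
u(s^q)=\pi^{-1}u(s)\pi
\]
for a Frobenius endomorphism $\pi$. So conjugation by $\pi$ contracts the family to a point, and this makes its analytic closure algebraic. The complex Ax--Lindemann theorem then shows that its Zariski closure in $X_C$ is weakly special (Theorem \ref{AL}). This argument takes the place of Serre--Tate coordinates.

Second, the ramification may be unbounded. Then inertia moves each point to many distinct points which are linked to it by isogenies of bounded degree. These isogenies persist in the limit, and a theorem of Orr produces weakly special subvarieties.

Several ideas are borrowed. Taking Zariski closures in characteristic $p$ and lifting them follows Xie \cite{Xie} and Qiu \cite{Qiu1}. Witt vector liftings of Igusa varieties appear in \cite{CS}. The contraction is a form of Dwork's trick. The use of Galois conjugates as Hecke translates comes from Edixhoven and Yafaev \cite{EY}. The passage from $p$-adic to complex period maps is that of Lawrence and Venkatesh \cite{LV}. Howe and Klevdal \cite{HK} prove a different $p$-adic Ax--Lindemann theorem, on local Shimura varieties.

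\subsubsection{Possible generalizations}
Theorem \ref{compact} (2) says nothing about highly ramified points near $Z^\ws$, so it does not contain all of Qiu's theorem. We do not know whether such points must approach a single weakly special subvariety. We also do not treat bad reduction, or $p$-divisible groups defined only over $C^\circ$. Our constants are not effective.

\subsection{A local Andr\'e--Pink theorem}

The Andr\'e--Pink conjecture describes how a subvariety meets one isogeny class. For Siegel spaces it was proved by Orr \cite{Orr} for curves and by Richard and Yafaev \cite{RY} in general. We obtain a finiteness statement whose hypothesis involves only a local Galois representation, and whose bound is uniform in the class.

For an abelian scheme $A$ over $K^\circ$, let $\delta(A)$ be the dimension of the $(-1)$-eigenspace of a Rosati involution on $\End(A_k)\otimes\BQ$. It depends only on the isogeny class of $A_k$. It equals $\dim A_k$ when $\End(A_k)$ is commutative.

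\begin{thm}\label{uniform}
Let $Z\subset X_C$ be an irreducible Hodge generic closed subvariety of positive dimension, and $K/\BQ_p$ a finite extension. There are a dense open subset $Z^0\subset Z$ and an integer $M$ with the following property. Let $A$ be any abelian scheme of relative dimension $g$ over $K^\circ$ such that
\[
\dim Z+\delta(A)<g(g+1)/2 .
\]
Then there are at most $M$ points $x\in Z^0\cap X(\bar\BZ_p)$ such that $V_p(A_x)$ and $V_p(A)$ are isomorphic as representations of some open subgroup of $\Gal(\bar\BQ_p/K)$.
\end{thm}

When $\End(A_k)$ is commutative, the theorem applies to Hodge generic curves for $g\geq3$, and to the Torelli locus for $g\geq7$. In particular, at most $M$ points of $Z^0$ are isogenous to $A$. If $A$ comes from a number field, this bound does not involve its height.

\subsubsection{Idea of the proof of Theorem \ref{uniform}}
Lawrence and Venkatesh \cite{LV} control the fibers of the period map on the points of one residue disc which are rational over one field. Theorem \ref{compact} reduces the points of all degrees to finitely many closed polydiscs. There we apply the Ax--Schanuel theorem to tuples of points.

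\subsection{Organization of the paper}
Section \ref{prelim} collects the results that we quote and the facts about periods that we need. Section \ref{disc} proves the Ax--Lindemann theorem for families with constant period. Section \ref{unram} applies it to points of bounded ramification. Theorems \ref{descent} and \ref{compact} are proved in Section \ref{pfmain}, and Theorem \ref{uniform} in Section \ref{pfuniform}.

\section{Weakly special subvarieties and crystalline periods}\label{prelim}

\subsection{Results of Mok, Orr, Pila, Tsimerman and Ullmo}

The Siegel upper half space $\BH_g$ is open in the complex Lagrangian Grassmannian $\CL$. Write $\unif$ for the uniformization of a connected component of $X(\BC)$, or of a power of $X(\BC)$. Points count as weakly special. A weakly special subvariety is called \emph{proper} if it has positive codimension. The following statements are not affected by the level structure.

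\begin{thm}[{Pila--Tsimerman \cite[Theorems 1.1 and 6.1]{PT}}]\label{PT}
Let $\Omega\subset\BH_g$ be a nonempty connected open subset of the smooth locus of an algebraic subvariety of $\CL$. Then the Zariski closure of $\unif(\Omega)$ is weakly special.
\end{thm}

\begin{thm}[{Mok--Pila--Tsimerman \cite[Theorem 1.1]{MPT}}]\label{MPT}
Let $Z'\subset X_\BC^m$ and $O\subset\CL^m$ be closed subvarieties with $\dim Z'+\dim O\leq\dim X_\BC^m$. Then every irreducible component of $O\cap\unif^{-1}(Z')$ maps into a proper weakly special subvariety of $X_\BC^m$.
\end{thm}

\begin{thm}[{Ullmo \cite{Ull}; see also \cite[\S7]{PT}}]\label{Ull}
If $Z\subset X_\BC$ is irreducible, Hodge generic and of positive codimension, then $Z^\ws\neq Z$.
\end{thm}

\begin{thm}[{Orr \cite[Theorem 1.3]{Orr}}]\label{Orr}
Let $Y\subset X_\BC$ be irreducible of positive dimension. If one isogeny class meets $Y$ in a Zariski dense set, then $Y^\ws=Y$.
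\end{thm}

\begin{cor}\label{Orrcor}
For every closed subvariety $Y\subset X_\BC$, each isogeny class meets $Y\setminus Y^\ws$ in a finite set.
\end{cor}

\begin{proof}
Otherwise, apply Theorem \ref{Orr} to a positive dimensional component of the Zariski closure of this set.
\end{proof}

\subsection{Limit loci}\label{loci}

Fix a nonprincipal ultrafilter on the positive integers. In this subsection, limits and the phrase ``almost all'' refer to it. Let $x_n\in X^m(C^\circ)$, and choose an affine open $U\subset X^m$ containing almost all $x_n$. Every $h\in\CO(U_C)$ is bounded on $U(C^\circ)$. Hence
\[
\{h:\ h(x_n)=0\text{ for almost all }n\}\qquad\text{and}\qquad\{h:\ \lim|h(x_n)|=0\}
\]
are prime ideals of $\CO(U_C)$. We call the closures in $X_C^m$ of their zero sets the \emph{exact locus} and the \emph{$p$-adic locus} of the sequence. They do not depend on $U$. The locus of a projection of the sequence is the closure of the projection of the locus.

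A closed subvariety $Z$ contains the exact locus if and only if almost all $x_n$ lie on $Z$. It contains the $p$-adic locus if and only if $\lim d(x_n,Z)=0$. For the last statement, note that the ideal of $Z$ in $\CO(U_{C^\circ})$ is finitely generated, because a flat algebra of finite type over a valuation ring is finitely presented.

\subsection{Crystalline periods}\label{periods}

Let $B$ be a $p$-adically complete ring without $p$-torsion, $U\subset X$ an affine open, and $x\in U(B)$. The module $H(x)=H^1_{\mathrm{dR}}(A_x/B)$ carries a symplectic form and a Lagrangian direct summand $\Fil(x)$. For an abelian scheme $A$ over $B/p$, let $\BD(A)$ be the value on $B$ of its contravariant Dieudonn\'e crystal. We use the following standard facts \cite{BBM,Kat2,Mes}.
\begin{itemize}
\item[(D1)] $\BD$ commutes with base change in $B$, and $H(x)=\BD(A_x\otimes B/p)$.
\item[(D2)] Over rings in which $p$ is nilpotent, quasi-isogenies of abelian schemes and of $p$-divisible groups lift uniquely along nilpotent thickenings.
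\item[(D3)] The map $x'\mapsto\Fil(x')\subset H(x')=H(x)$ is a bijection from the points $x'\in U(B)$ congruent to $x$ modulo $p^2$ to the Lagrangian direct summands congruent to $\Fil(x)$ modulo $p^2$.
\end{itemize}

\subsubsection{The period map}\label{permap}
For $x\in X(C^\circ)$, the points congruent to $x$ modulo $p^2$ form a closed polydisc $\CB_x$. The map in (D3) is an analytic isomorphism $P_x$ from $\CB_x$ onto a polydisc in the Lagrangian Grassmannian of $H(x)[1/p]$. The identification $H(x')=H(x)$ is parallel transport for the Gauss--Manin connection \cite{BO}.

This connection is algebraic. Therefore, under $C\simeq\BC$, the Taylor series of $P_x$ at any point of $\CB_x$ is the Taylor series of a local inverse of $\unif$, up to a linear symplectic isomorphism $H(x)[1/p]\simeq\BC^{2g}$. See also \cite[\S3]{LV}.

\subsubsection{Framings}
Let $R$ be a perfect domain containing $k$, and $D$ an isocrystal over $k$. We call $D\otimes_WW(R)$, with its Frobenius $\varphi$, a constant isocrystal. Every morphism between constant isocrystals is defined over $k$. To see this, embed $R$ in an algebraically closed field and use the Dieudonn\'e--Manin classification.

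A \emph{framing} of $\bar\xi\in X(R)$ is a $\varphi$-equivariant isomorphism
\[
\iota:\BD(A_{\bar\xi})[1/p]\simeq D\otimes_WW(R).
\]
By the preceding remark, the polarization gives a symplectic form on $D$.

Let $F/L$ be a finite extension with uniformizer $\varpi$. Put $W_F(R)=W(R)\otimes_WF^\circ$. Its elements have unique expansions $\sum[r_i]\varpi^i$, and we call the $r_i\in R$ their digits. Let $\xi\in U(W_F(R))$ have reduction $\bar\xi$ modulo $\varpi$. By (D2), the identity of $A_{\bar\xi}$ lifts to a quasi-isogeny between $A_\xi\otimes W_F(R)/p$ and $A_{\bar\xi}\otimes_RW_F(R)/p$. So a framing gives an isomorphism, again written
\[
\iota:H(\xi)[1/p]\simeq D\otimes_WW_F(R).
\]

\begin{defn}
We say that $\xi$ has \emph{constant period} $f$ if $f$ is a Lagrangian subspace of $D_F$ and $\iota(\Fil(\xi)[1/p])=f\otimes_{F^\circ}W_F(R)$.
\end{defn}

For $R=k$, every framed point has a period $f$. The pair $(D,f)$ is the filtered isocrystal of $A_\xi[p^\infty]$, and it is an isogeny invariant.

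\begin{lem}\label{framing}
Let $R_0$ be a finitely generated domain over $k$, and $\bar\xi\in X(R_0)$. After inverting a nonzero element, $R_0$ is smooth and $\bar\xi$ has a framing over the perfection $R$ of a connected profinite \'etale cover of $R_0$.
\end{lem}

\begin{proof}
We may assume that $R_0$ is smooth and that the Newton polygon is constant. Let $R$ be the perfection of the universal profinite \'etale cover. By \cite[Theorem 2.1 and Proposition 1.3]{OZ}, $A_{\bar\xi}[p^\infty]$ is isogenous over $R$ to a direct sum of isoclinic, completely slope divisible groups. On the Dieudonn\'e module of each summand, some operator $p^{-a}\varphi^b$ is bijective. Since $R$ has no nontrivial connected finite \'etale cover, this module has a basis of vectors fixed by the operator \cite[Proposition 4.1.1]{Kat1}. The fixed vectors form a $\varphi$-stable finite free $W(\BF_{p^b})$-module. This gives the framing.
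\end{proof}

\subsection{Two finiteness properties}\label{finiteness}

From now on, $\Sigma$ is as in Theorem \ref{compact}. We attach to it a finite extension $F_0/L$ and a set $\CP$ of $p$-divisible groups of height $2g$ over $F_0^\circ$.
\begin{itemize}
\item If $\Sigma=\Sigma_\CG$, then $\CP=\{\CG\}$, and $F_0$ is a field over which $\CG$ is defined.
\item If $\Sigma=\Sigma_K$, then $F_0=KL$, and $\CP$ consists of the groups coming from $K^\circ$.
\end{itemize}

\begin{lem}\label{fields}
For every $b$, there is a finite extension $F/F_0$ with the following property. For every $\CG\in\CP$, each extension of $F_0$ of degree at most $b$ inside the division field of $\CG$ is contained in $F$.
\end{lem}

\begin{proof}
The Galois group of the division field is a closed subgroup of $\GL_{2g}(\BZ_p)$. Its number of topological generators is therefore bounded in terms of $p$ and $g$ \cite[Theorem 5.2]{DDMS}. So the intersection of its open subgroups of index at most $b$ is a characteristic subgroup of index at most some $b'=b'(b,p,g)$. Let $F_\CG$ be its fixed field. This settles the case $\CP=\{\CG\}$.

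If $\CG$ comes from $K^\circ$, then $F_\CG$ is the completion of a finite extension $E/K^{\mathrm{ur}}$ which is Galois over $K$. Let $K'\subset E$ be the fixed field of a lifting of Frobenius. Then $[K':K]\leq b'$ and $F_\CG=K'L$. There are finitely many such $K'$.
\end{proof}

Suppose that $\Sigma=\Sigma_K$. Let $\BF_{p^a}$ be the residue field of $K$, and $\tau$ the Frobenius of $F_0/K$. For an isocrystal $D$ of dimension $2g$, the operator $\Phi=\varphi^a\otimes\tau$ acts on $\bigwedge^gD_{F_0}$. Put $\ell=\binom{2g}{g}^2$.

\begin{lem}\label{tau}
Suppose that $(D,f)$ is the filtered isocrystal of a $p$-divisible group over $K^\circ$, with $\dim f=g$. Fix a basis of any $\Phi$-stable $K$-form of $\bigwedge^gD_{F_0}$. Then the line $\bigwedge^gf$ has a generator whose coordinates lie in a $\tau$-stable $K$-subspace of $F_0$ of dimension at most $\ell$.
\end{lem}

\begin{proof}
The $p$-divisible group gives a second $\Phi$-stable $K$-form, which contains a generator of $\bigwedge^gf$. The transition matrix $G$ between bases of the two forms satisfies $\tau(G)=A_1^{-1}GA_2$. Here $A_1$ and $A_2$ are the two matrices of $\Phi$, and have entries in $K$. Take the $K$-span of the entries of $G$.
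\end{proof}

We return to both cases. A power series is \emph{restricted} if its coefficients tend to $0$.

\begin{lem}\label{param}
Let $f_n\subset D_{F_0}$ be subspaces of dimension $g$ such that each $(D,f_n)$ is isomorphic to the filtered isocrystal of a member of $\CP$. After passing to a subsequence, there are an integer $r$, a restricted power series $w(z)$ in $r$ variables with coefficients in $\bigwedge^gD_{F_0}$, and points $z_n\to0$ in $\BZ_p^r$, such that $w(0)\neq0$ and $w(z_n)$ generates $\bigwedge^gf_n$.
\end{lem}

\begin{proof}
Suppose that $\CP=\{\CG\}$. Then each $f_n$ is the image of $f_1$ under an automorphism of $D$. The endomorphisms of the isocrystal $\bigwedge^gD$ form a finite dimensional $\BQ_p$-algebra. So the lines $\bigwedge^gf_n$ have generators in one finite dimensional $\BQ_p$-vector space. After scaling them by powers of $p$ and passing to a subsequence, they converge to a nonzero vector. We may take $w$ to be affine linear.

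Suppose that $\Sigma=\Sigma_K$. Fix a basis as in Lemma \ref{tau}, and let $w_n$ be the coordinate vectors given there, scaled by $K^\times$ to have norm $1$. Since $\tau$ is an isometry, there are monic polynomials $Q_n$ of degree $\ell$ over $K^\circ$ with $Q_n(\tau)w_n=0$. Pass to a subsequence such that $Q_n=Q+\Delta_n$, where $\Delta_n\to0$ and $p\mid\Delta_n$.

Modulo the maximal ideal, $Q(\tau):F_0^\circ\to F_0^\circ$ is a nonzero additive polynomial on $k$. Hence $Q(\tau)$ is surjective, and its kernel is a finite free $K^\circ$-module. It has a $K^\circ$-linear right inverse $\Psi$, obtained by lifting an orthonormal basis of $F_0^\circ$. Since $Q(\tau)(1+\Psi\Delta_n(\tau))=Q_n(\tau)$, the vectors
\[
v_n=(1+\Psi\Delta_n(\tau))w_n
\]
have coordinates in $\ker Q(\tau)$. They have norm $1$, so we may assume that $v_n\to v\neq0$. Now
\[
w_n=\sum_{i\geq0}(-\Psi\Delta_n(\tau))^iv_n .
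\]
The right side is a restricted power series in the $\BZ_p$-coordinates of $(\Delta_n/p,\ v_n-v)$, with constant term $v$.
\end{proof}

\section{The perfectoid disc and families with constant period}\label{disc}

\subsection{Functions on the perfectoid disc}

Let $S=\bigcup_jk[[t^{1/p^j}]]$. Then $W(S)$ is the $p$-adic completion of $\bigcup_jW[[t^{1/p^j}]]$. Let $\cD$ be the set of $s\in C$ with $|s|<1$, each equipped with a compatible system of $p$-power roots. These are the $C$-points of the perfectoid open unit disc. Substituting $s$ for $t$ gives a homomorphism $W(S)\to C^\circ$, written $a\mapsto a(s)$.

\begin{lem}\label{identity}
Let $a\in W(S)\otimes_WC$. Then $a(s)\to a(0)$ as $|s|\to0$. If $a\neq0$, then each compact subinterval of $(0,1)$ contains only finitely many numbers $|s|$ with $a(s)=0$. In particular, $W(S)\otimes_WC$ is a domain.
\end{lem}

\begin{proof}
The element $a$ has an expansion $\sum a_\alpha t^\alpha$, with $\alpha\in\BZ[1/p]_{\geq0}$ and bounded coefficients. For each $\eta>0$, the exponents $\alpha$ with $|a_\alpha|>\eta$ have bounded denominators. This gives the first statement.

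If $a\neq0$, the expansion is nonzero. For $a\in W(S)$, divide by a power of $p$ and reduce modulo $p$. In general, use a basis of $C$ over $L$. When $|s|$ ranges over a compact subinterval of $(0,1)$, only finitely many terms can realize $\max_\alpha|a_\alpha||s|^\alpha$. Any two of them have equal size for at most one value of $|s|$.
\end{proof}

\subsection{Contractions}

\begin{lem}\label{cone}
Let $T$ be a diagonalizable automorphism of a finite dimensional $C$-vector space $\mathfrak n$, whose eigenvalues have absolute value less than $1$. Let $E\subset\mathfrak n$ be a subset containing $0$, and $V$ its reduced Zariski closure. Let $h$ be a power series converging near $0$. Suppose that for each $v\in E$ we have $h(T^nv)=0$ for all large $n$. Then $h$ vanishes on $V$ near $0$.
\end{lem}

\begin{proof}
In eigencoordinates, group the monomials of $h$ as $h=\sum_\lambda h_\lambda$, where $h_\lambda\circ T=\lambda h_\lambda$. For each $\eta>0$, only finitely many monomials have an eigenvalue of absolute value at least $\eta$. So each $h_\lambda$ is a polynomial.

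Let $v\in E$. Choose $n_0$ such that $v'=T^{n_0}v$ lies in a closed polydisc of convergence and
\[
\sum_\lambda\lambda^nh_\lambda(v')=0\qquad\text{for all }n\geq0 .
\]
The numbers $h_\lambda(v')$ are bounded. Suppose that they are not all zero, and let $\rho$ be the largest $|\lambda|$ with $h_\lambda(v')\neq0$. The terms with $|\lambda|<\rho$ contribute $o(\rho^n)$. Hence the finite sum over $|\lambda|=\rho$ is also $o(\rho^n)$. Apply this to consecutive values of $n$ and invert a Vandermonde matrix. We find that each term of the finite sum is $o(\rho^n)$, a contradiction.

Thus $h_\lambda(v)=\lambda^{-n_0}h_\lambda(v')=0$. So every $h_\lambda$ vanishes on $V$.
\end{proof}

\subsection{An Ax--Lindemann theorem}

For $\xi\in U(W_F(R))$, the \emph{Zariski closure of $\xi$} means the closure of the image of $\Spec(W(R)\otimes_WC)\to X_C$.

\begin{thm}\label{AL}
Let $\xi\in X(W_F(S))$ have constant period. Suppose that $\bar\xi\in X(\BF_q[[t]])$ for a finite field $\BF_q\subset k$. Then the Zariski closure $Y$ of $\xi$ is weakly special.
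\end{thm}

\begin{proof}
The ring $W_F(S)$ is local, so $\xi$ factors through an affine open $U$ on which $H^1_{\mathrm{dR}}$ is free. By Lemma \ref{identity}, $Y$ is irreducible. Let $\iota$ be the framing and $f\subset D_F$ the period. Put $x=\xi(0)$. Using $\iota(0)$, we regard $P=P_x$ as a map to the Lagrangian Grassmannian of $D_C$.

\emph{Step 1: the period of $\xi(s)$.}
Let $\bar A=A_{\bar\xi}$. For $s\in\cD$, let $\bar A_s$ be its pullback to $C^\circ/p$. The framing identifies $\BD(\bar A_s)[1/p]$ with $D_C$. The abelian schemes $\bar A_s$ and $\bar A_0$ agree modulo the nilpotent ideal $(s)$. By (D2), the identity lifts to a quasi-isogeny $\rho_s:\bar A_0\to\bar A_s$, which respects the polarizations. Put
\[
u(s)=\BD(\rho_s)\in\Sp(D_C).
\]

By Lemma \ref{identity}, $\xi(s)\to x$ as $|s|\to0$. If $\xi(s)\in\CB_x$, consider the composite quasi-isogeny
\[
\bar A_0\to A_x\otimes C^\circ/p=A_{\xi(s)}\otimes C^\circ/p\to\bar A_s .
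\]
It is the identity modulo $(\varpi,s)$, so it equals $\rho_s$. Hence $u(s)=\iota(0)\,e(s)\,\iota(s)^{-1}$, where $e(s):H(\xi(s))\to H(x)$ is parallel transport. In a basis of $H^1_{\mathrm{dR}}$ over $U$, we have $e(s)\to1$ and $\iota(s)\to\iota(0)$. Therefore
\begin{equation}\label{per}
P(\xi(s))=u(s)f\ \text{ for small }|s|,\qquad u(s)\to1\ \text{ as }|s|\to0 .
\end{equation}

\emph{Step 2: the Frobenius equation.}
Let $\phi$ be the $k$-linear automorphism $t\mapsto t^q$ of $S$. On $\BF_q[[t]]$ it is the $q$-th power map. So $\phi^*\bar A=\bar A^{(q)}$, and we have the Frobenius isogeny $\Fr:\bar A\to\phi^*\bar A$.

Since $\phi$ is $k$-linear, $\phi^*\iota$ is a framing of $\phi^*\bar A$ by the same $D$. In these framings $\BD(\Fr)$ is an automorphism of a constant isocrystal. So it is an automorphism $\pi$ of $D$. At a point $s$, we get an isogeny $\Fr_s:\bar A_s\to\bar A_{s^q}$ with $\BD(\Fr_s)=\pi$. At $s=0$ this is the Frobenius endomorphism of an abelian variety over $\BF_q$. Thus $\pi$ is semisimple.

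The quasi-isogenies $\Fr_s\circ\rho_s$ and $\rho_{s^q}\circ\Fr_0$ agree modulo $(s)$, so they are equal. Applying $\BD$, we obtain
\begin{equation}\label{frob}
u(s^q)=\pi^{-1}u(s)\pi .
\end{equation}

\emph{Step 3: algebraicity.}
Let $T(v)=\pi^{-1}v\pi$ on $\End(D_C)$. Let $\mathfrak n$ be the sum of the eigenspaces of $T$ whose eigenvalues have absolute value less than $1$. Put $v(s)=u(s)-1$. By \eqref{per} and \eqref{frob}, $T^nv(s)=v(s^{q^n})$ tends to $0$. So $v(s)\in\mathfrak n$.

Let $V\subset\mathfrak n$ be the Zariski closure of $\{v(s):s\in\cD\}$. The formula $\mu(v)=(1+v)f$ defines a morphism from $V$ to the Lagrangian Grassmannian, with $\mu(0)=P(x)$. For $h\in\CO(U_C)$, let $\tilde h=h\circ P^{-1}\circ\mu$. This is the germ of an analytic function on $V$ at $0$, so it is the restriction of a convergent power series on $\mathfrak n$. By \eqref{per},
\[
\tilde h(v(s))=h(\xi)(s)\qquad\text{for small }|s| .
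\]
If $\tilde h=0$, Lemma \ref{identity} gives $h(\xi)=0$. If $h(\xi)=0$, Lemma \ref{cone} gives $\tilde h=0$. Thus the ideal of $Y$ is the kernel of
\begin{equation}\label{kernel}
\CO(U_C)\to\hat\CO_{V,0},\qquad h\mapsto\tilde h .
\end{equation}

\emph{Step 4: passage to $\BC$.}
By \ref{permap}, the homomorphism \eqref{kernel} is also induced by the complex analytic germ $\unif\circ\mu$ on $V(\BC)$ at $0$. Its kernel is prime. Hence one of the finitely many branches of $V(\BC)$ at $0$ has Zariski dense image in $Y$. By analytic continuation, so does every nonempty open subset of an irreducible representative of this branch.

Choose a connected such subset on which $V$ is smooth, and on which $\mu$ is a submersion onto an open subset $\Omega$ of the smooth locus of an algebraic subvariety of $\CL$. Then $Y$ is the Zariski closure of $\unif(\Omega)$, and Theorem \ref{PT} applies.
\end{proof}

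\begin{cor}\label{ALglobal}
Let $R_0$ be a smooth domain of finite type over $k$, and $R$ the perfection of a connected profinite \'etale cover of $R_0$. Let $\xi\in U(W_F(R))$ have constant period, with $\bar\xi\in U(R_0)$. Then the Zariski closure of $\xi$ is weakly special.
\end{cor}

\begin{proof}
Choose a closed point of $\Spec R_0$, and elements of $R_0$ forming local coordinates at it. These data, together with $R_0$ and $\bar\xi$, descend to some $\BF_q$. Send the coordinates to elements of $t\BF_q[[t]]$ which are algebraically independent over $k$. This gives a homomorphism $R_0\to k[[t]]$, which is injective by a count of transcendence degrees.

Since $k[[t]]$ is strictly henselian, the homomorphism extends to $R\to S$. The extension is injective, because $R$ is a domain integral over $R_0$. So $\xi$ and its image in $X(W_F(S))$ have the same Zariski closure. Apply Theorem \ref{AL} to this image.
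\end{proof}

\section{Points of bounded ramification}\label{unram}

In this section, $F$ is a finite extension of $F_0$, and $x_n$ is a sequence in $\Sigma\cap X(F^\circ)$. We pass to subsequences without changing the notation.

\subsection{Interpolation}

We may assume that all $x_n$ lie in one affine open $U\subset X$, over which $H^1_{\mathrm{dR}}$ has a symplectic basis whose first $g$ vectors span $\Fil$. Write $W_F(R)\langle z\rangle$ for the ring of restricted power series over $W_F(R)$, and $\|\cdot\|$ for the $\varpi$-adic norm on $W_F(R)[1/p]$.

\begin{lem}\label{interp}
After passing to a subsequence, there are rings $R_0\subset R$ as in Corollary \ref{ALglobal}, $k$-algebra homomorphisms $y_n:R\to k$, points $z_n\to0$ in some $\BZ_p^r$, and $\Xi\in U(W_F(R)\langle z\rangle)$, with the following properties.

(1) For every $b\in W_F(R)[1/p]$, we have $|y_n(b)|=\|b\|$ for all large $n$.

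(2) $\Xi$ is independent of $z$ modulo $p^2$, and its reduction modulo $\varpi$ lies in $U(R_0)$.

(3) For each $z\in\BZ_p^r$, the point $\Xi(z)$ has constant period.

(4) $y_n(\Xi(z_n))=x_n$.

If the $x_n$ are all congruent modulo $p^2$, then $R=k$.
\end{lem}

\begin{proof}
Embed $U$ in an affine space. The digits of the coordinates of $x_n$ modulo $p^2$ form a point $a_n$ of an affine space over $k$. Choose a minimal closed subvariety which contains $a_n$ for infinitely many $n$, and keep only those $n$. This subvariety is irreducible; write it as $\Spec R_0$. A nonzero element of $R_0$ vanishes at $a_n$ for only finitely many $n$. If the $x_n$ are all congruent modulo $p^2$, then $R_0=k$.

The tautological digits define a point of $U(W_F(R_0^{\mathrm{perf}})/p^2)$, because the equations of $U$ hold at all $a_n$. By smoothness, it lifts to $\xi_0\in U(W_F(R_0^{\mathrm{perf}}))$. Its reduction lies in $U(R_0)$. After a localization, Lemma \ref{framing} gives a ring $R$ and a framing $\iota$ by an isocrystal $D$. Extend $a_n$ to $y_n:R\to k$. Each nonzero element of $R$ divides a nonzero element of $R_0$. Applying this to the leading digit of $b$ proves (1).

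We have $x_n\equiv y_n(\xi_0)$ modulo $p^2$. So $y_n(\iota)$ frames $x_n$. Let $f_n\subset D_F$ be the period of $x_n$. Since $x_n\in\Sigma$, Lemma \ref{param} applies to the $f_n$ and gives $w(z)$ and $z_n$. In particular, $f_n$ converges to a Lagrangian $f$.

Choose a symplectic basis of $D_F$ whose first $g$ vectors span $f$. The Lagrangians near $f$ are graphs of symmetric matrices, whose entries are ratios of Pl\"ucker coordinates up to sign. Substitute $w(z)$ in the formulas for the entries on and above the diagonal, and rescale $z$ by a power of $p$. We obtain a symmetric matrix over $F^\circ\langle z\rangle$ whose graph $f(z)$ satisfies $f(z_n)=f_n$ and $f(0)=f$.

In the chosen basis of $H(\xi_0)$, the module $\iota^{-1}f(z)$ is spanned by the columns of a matrix $\binom{a(z)}{b(z)}$. Here $a(z)$ and $b(z)$ are $g\times g$ matrices over $W_F(R)\langle z\rangle[1/p]$. At $(y_n,z_n)$ these columns span $\Fil(x_n)[1/p]$, which is the graph of a matrix divisible by $p^2$. So every maximal minor $m(z)$ other than $\det a(z)$ satisfies
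\[
|y_n(m(z_n))|\leq|p^2|\,|y_n(\det a(z_n))| .
\]
Let $n\to\infty$ and use (1). We get $\|m(0)\|\leq|p^2|\,\|\det a(0)\|$. The maximal minors do not all vanish at $0$, so $\det a(0)\neq0$.

Invert one more element of $R_0$, so that the leading digit of $\det a(0)$ becomes a unit of $R$. After rescaling $z$ again, $a(z)$ is invertible and $b(z)a(z)^{-1}$ has entries in $p^2W_F(R)\langle z\rangle$. Its graph is Lagrangian. By (D3), this graph is $\Fil(\Xi)$ for a point $\Xi\equiv\xi_0$ modulo $p^2$. This gives (2) and (3). The injectivity in (D3) gives (4).
\end{proof}

\subsection{Weakly special subvarieties through the points}

\begin{prop}\label{bounded}
After passing to a subsequence, there are weakly special subvarieties $Y$ and $Y_n$ of $X_C$ with the following properties.

(1) $x_n\in Y_n$ and $d(x_n,Y)\to0$.

(2) If the $x_n$ are pairwise incongruent modulo $p^2$, then $Y$ and the $Y_n$ have positive dimension. If they are all congruent modulo $p^2$, then $x_n$ converges in $X(F^\circ)$.

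(3) Let $Z\subset X_C$ be closed. If $d(x_n,Z)\to0$, then $Y\subset Z$. If all $x_n$ lie on $Z$, then $Y_n\subset Z$ for all large $n$.
\end{prop}

\begin{proof}
We use Lemma \ref{interp}. Let $Y$ and $Y_n$ be the Zariski closures of $\Xi(0)$ and $\Xi(z_n)$. They are weakly special by Corollary \ref{ALglobal}.

The point $x_n=y_n(\Xi(z_n))$ lies on $Y_n$. It is congruent to $y_n(\Xi(0))\in Y$ modulo the coordinates of $z_n$. This proves (1).

For any $z$, the Zariski closure of $\Xi(z)$ contains all the points $y_j(\Xi(z))$, and $y_j(\Xi(z))\equiv x_j$ modulo $p^2$. This proves the first half of (2). In the second half we have $R=k$, so $x_n=\Xi(z_n)\to\Xi(0)$.

For (3), take a generator of the ideal of $Z$ in $\CO(U_C)$. Write it as $\sum c_ih_i$, with $h_i\in\CO(U_{F^\circ})$ and with $c_i\in C$ linearly independent over $F$. The values $h_i(x_n)$ lie in the complete field $F$. So they tend to $0$ if $d(x_n,Z)\to0$, and they vanish if $x_n\in Z$. Fix one $h_i$, and put $G=h_i(\Xi)\in W_F(R)\langle z\rangle$. Then
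\[
h_i(x_n)=y_n(G(z_n)).
\]
If these values tend to $0$, Lemma \ref{interp} (1) gives $G(0)=0$. This proves that $Y\subset Z$.

Now suppose that the values vanish. We must show that $G(z_n)=0$ for large $n$. Lift an $\BF_p$-basis of $W_F(R)/p$ to an orthonormal $\BZ_p$-basis $(e_j)$ of $W_F(R)$. Write $G=\sum G_je_j$, with $G_j\in\BZ_p\langle z\rangle$ tending to $0$. Let $\mathfrak a$ be the ideal generated by the $G_j$ in this noetherian ring. By the Artin--Rees lemma, $G_j\in p\mathfrak a$ for all $j$ outside a finite set $J$.

If $G(z_n)\neq0$, let $p^a$ generate the ideal $\mathfrak a(z_n)\subset\BZ_p$. Then $p^{-a}G(z_n)$ reduces modulo $p$ to a nonzero element of the finite set $\sum_{j\in J}\BF_pe_j$. This set does not depend on $n$. For large $n$, the map $y_n$ kills none of its nonzero elements, by Lemma \ref{interp} (1). Since $y_n(G(z_n))=0$, we conclude that $G(z_n)=0$ for large $n$.
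\end{proof}

\section{Proof of Theorems \ref{descent} and \ref{compact}}\label{pfmain}

We first bound the ramification. Then we combine this bound with Proposition \ref{bounded}.

\subsection{Galois conjugates and isogenies}

Let $F_1/F_0$ be a finite Galois extension and $x\in X(F_1^\circ)$. Let $\alpha:A_x[p^\infty]\to\CG$ be an isogeny over $F_1^\circ$, with $\CG\in\CP$. Put $\Lambda=\alpha(T_pA_x)\subset V_p\CG$. Since $k$ is algebraically closed, all conjugates of $x$ over $F_0$ have the same reduction.

\begin{lem}\label{conj}
Let $\sigma\in\Gal(\bar L/F_0)$.

(1) If $p^r\Lambda\subset\sigma\Lambda$, then there is an isogeny $A_x\to A_{\sigma x}$ which multiplies the polarization by $p^{2r}$.

(2) The following are equivalent: $\sigma\Lambda=\Lambda$; $\sigma x=x$; $\sigma x\equiv x$ modulo $p^2$.
\end{lem}

\begin{proof}
The quasi-isogeny $\psi=({}^\sigma\alpha)^{-1}\circ\alpha$ from $A_x[p^\infty]$ to $A_{\sigma x}[p^\infty]$ is the identity on the special fiber. Moreover, ${}^\sigma\alpha(T_pA_{\sigma x})=\sigma\Lambda$.

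If $p^r\Lambda\subset\sigma\Lambda$, then $p^r\psi$ is an isogeny by Tate's theorem \cite{Tat}. By the Serre--Tate theorem \cite{Kat2} and algebraization, multiplication by $p^r$ on the special fiber lifts to an isogeny $A_x\to A_{\sigma x}$. Its effect on the polarizations can be read on the special fiber. This proves (1).

If $\sigma\Lambda=\Lambda$, take $r=0$. The lifting is an isomorphism which respects the polarizations and the level structures. So $\sigma x=x$.

Suppose that $\sigma x\equiv x$ modulo $p^2$. By (D2), $\psi$ is the identity modulo $p^2$. Since $\psi$ is defined over $F_1^\circ$, the identification $H(\sigma x)=H(x)$ respects $\Fil$. So $\sigma x=x$ by (D3). Then $\psi=1$ by (D2), and so $\sigma\Lambda=\Lambda$.
\end{proof}

\begin{lem}\label{lattice}
For every $M$, there is $r=r(M,p,g)$ with the following property. Let $\Gamma\subset\GL_{2g}(\BQ_p)$ be a compact subgroup, and $\Lambda$ a lattice whose $\Gamma$-orbit has at least $r$ elements. Then at least $M$ lattices in this orbit contain $p^r\Lambda$.
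\end{lem}

\begin{proof}
The group $\Gamma$ preserves some lattice. After passing to a subgroup of bounded index, it acts trivially on that lattice modulo $p^2$. Then $\Gamma$ is a pro-$p$ group. For $\gamma\in\Gamma$, the matrix $\beta=p^{-3}(\gamma^p-1)$ has integral characteristic polynomial, and
\[
\gamma=\sum_{i\geq0}\binom{1/p}{i}p^{3i}\beta^i .
\]
The coefficients lie in $\BZ_p$ and tend to $0$. By the Cayley--Hamilton theorem, $\gamma\in\sum_{i<2g}\BZ_p\beta^i$. So the operator norm attached to $\Lambda$ satisfies
\begin{equation}\label{root}
\|\gamma\|\leq(p^3\|\gamma^p\|)^{2g}.
\end{equation}

Choose $a$ with $p^a\geq M$. Let $\Gamma_0$ be the stabilizer of $\Lambda$. If $r$ is large, then $[\Gamma:\Gamma_0]\geq p^a$. Since $\Gamma$ is pro-$p$, there is a subgroup $\Gamma_1\supset\Gamma_0$ with $[\Gamma_1:\Gamma_0]=p^a$. Each $\gamma\in\Gamma_1$ permutes $\Gamma_1/\Gamma_0$ in cycles of $p$-power length, so $\gamma^{p^a}\in\Gamma_0$. Applying \eqref{root} $a$ times, we bound $\|\gamma\|$ on $\Gamma_1$ in terms of $a$, $p$ and $g$. Thus the $p^a$ lattices in $\Gamma_1\Lambda$ all contain $p^r\Lambda$, if $r$ is large enough.
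\end{proof}

\subsection{Unbounded ramification}

\begin{prop}\label{ramified}
Let $x_n\in\Sigma$ satisfy $[F_0(x_n):F_0]\to\infty$. Let $Y$ be the exact locus or the $p$-adic locus of this sequence. Then $Y^\ws=Y$.
\end{prop}

\begin{proof}
Choose an increasing sequence of finite extensions $F_n/F_0$ with union $\bar L$. Let it grow so slowly that $[F_n(x_n):F_n]\to\infty$.

For any $\sigma_n\in\Gal(\bar L/F_n)$, the sequence $\sigma_nx_n$ also has locus $Y$. For the exact locus, the two ideals are generated by functions with coefficients in $\bar L$, and each such function is fixed by $\sigma_n$ for large $n$. For the $p$-adic locus, we have $|h(\sigma_nx_n)|=|(\sigma_n^{-1}h)(x_n)|$, and the coefficients of $\sigma_n^{-1}h$ tend to those of $h$.

Fix $M$, and let $r$ be as in Lemma \ref{lattice}. Apply that lemma to the image of $\Gal(\bar L/F_n)$ and to the lattice attached to $x_n$. By Lemma \ref{conj}, for large $n$ we find $M$ conjugates of $x_n$ over $F_n$, starting with $x_n$ itself, such that:
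\begin{itemize}
\item they are pairwise incongruent modulo $p^2$;
\item each receives an isogeny from $A_{x_n}$ which multiplies the polarization by $p^{2r}$.
\end{itemize}
Let $T\subset X_C^M$ be the locus of this sequence of tuples. It is irreducible, and it dominates $Y$ under each projection. By the first property, no two coordinates are identically equal on $T$. The second property defines a closed subset of $X_C^M$, because Hecke correspondences are finite. Hence the coordinates of every point of $T$ lie in one isogeny class.

Suppose that $Y^\ws\neq Y$. The tuples whose coordinates are distinct and lie outside $Y^\ws$ form a dense open subset of $T$. Its first projection contains a dense open subset $Y_M$ of $Y$. Since $C$ is uncountable, some point lies in all the $Y_M$. Its isogeny class meets $Y\setminus Y^\ws$ in an infinite set. This contradicts Corollary \ref{Orrcor}.
\end{proof}

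\subsection{Proof of Theorem \ref{compact}}

We prove both parts together. In part (2), let $\Sigma(c)$ be the displayed set. In part (1), let $\Sigma(c)=\Sigma\cap(Z\setminus Z^\ws)$ for all $c>0$.

First, the degree over $F_0$ is bounded on $\Sigma(c)$ for some $c$. Otherwise, choose $x_n\in\Sigma(1/n)$ of degree at least $n$. Let $Y$ be the exact locus in part (1), and the $p$-adic locus in part (2). By \ref{loci}, $Y\subset Z$ and $Y\not\subset Z^\ws$. But Proposition \ref{ramified} gives $Y=Y^\ws\subset Z^\ws$, a contradiction.

By Lemma \ref{conj} (2), for $x\in\Sigma$ the field $F_0(x)$ lies in the division field of a member of $\CP$. So Lemma \ref{fields} gives a finite extension $F/F_0$ with $\Sigma(c)\subset X(F^\circ)$.

Next, after decreasing $c$, the set $\Sigma(c)$ has finite image in $X(F^\circ/p^2)$. Otherwise, choose points $x_n\in\Sigma(c/n)$ which are pairwise incongruent modulo $p^2$, and apply Proposition \ref{bounded}. In part (1), we get $x_n\in Y_n\subset Z^\ws$ for infinitely many $n$. In part (2), we get $Y\subset Z^\ws$, so $d(x_n,Z^\ws)\leq d(x_n,Y)\to0$ along a subsequence. Both conclusions contradict the definition of $\Sigma(c)$.

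Finally, every sequence in $\Sigma(c)$ now has a subsequence which is constant modulo $p^2$. By Proposition \ref{bounded} (2), a further subsequence converges in $X(F^\circ)$. \qed

\subsection{Proof of Theorem \ref{descent}}

By Theorem \ref{compact}, the points in question lie in $X(F^\circ)$ and fall into finitely many classes modulo $p^2$. Enlarging $K$ keeps these points in $\Sigma_K$. So we may assume that $F=KL$, and that each class contains a point $x_0\in X(K^\circ)$.

Let $x$ be one of our points in the class of $x_0$. The space $\bigwedge^gH(x_0)[1/p]$ is a $\Phi$-stable $K$-form as in Lemma \ref{tau}. Hence, in a basis of this space, $P_{x_0}(x)$ has Pl\"ucker coordinates $w_I$ lying in a $\tau$-stable $K$-subspace $V\subset F$ of dimension at most $\ell$.

There is an integer $e\geq1$, depending only on $K$ and $\ell$, such that $\tau^e\equiv1$ modulo $p^2$ on $V\cap F^\circ$. So $i\mapsto\tau^{ei}|_V$ is given by a restricted power series in $i\in\BZ_p$. The same is then true of the functions
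\[
i\longmapsto\tau^{ei}(w_I)\,w_J-w_I\,\tau^{ei}(w_J).
\]
The map $P_{x_0}$ is defined over $K$, so it commutes with $\tau$. Since $x$ is algebraic over $\BQ_p$, it is fixed by a positive power of $\tau$. So these functions have infinitely many zeros, and they vanish identically by Strassmann's theorem.

Take $i=1$. As $P_{x_0}$ is injective, we get $\tau^ex=x$. Thus $x$ is rational over the unramified extension of $K$ of degree $e$. \qed

\section{Proof of Theorem \ref{uniform}}\label{pfuniform}

Put $m=g(g+1)/2$. We may assume that $\dim Z<m$. Then $Z^\ws\neq Z$ by Theorem \ref{Ull}.

For $A$ as in the theorem, let $\Sigma(A)$ be the set of $x\in X(\bar\BZ_p)$ such that $V_p(A_x)$ and $V_p(A)$ are isomorphic on an open subgroup of the Galois group. By Tate's theorem \cite{Tat}, $A_x[p^\infty]$ and $A[p^\infty]$ are then isogenous over the ring of integers of a finite extension of $K$. In particular, $\Sigma(A)\subset\Sigma_K$.

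By Theorem \ref{compact}, finitely many polydiscs $\CB=\CB_{x_0}$ cover $\Sigma_K\cap(Z\setminus Z^\ws)$. They do not depend on $A$. So it suffices to find $Z^0$ and $M$ for the points in one of them.

\subsection{Periods in one polydisc}

Write $P=P_{x_0}$, and let $\bar A$ be the reduction of $A_{x_0}$ over $k$. Let $E$ be the $C$-algebra generated by the action of $\End(\bar A)$ on $H(x_0)\otimes C$. It is stable under the symplectic adjoint $a\mapsto a^*$, which corresponds to the Rosati involution. Let $I=\{a\in E:a^*a=1\}$.

\begin{lem}\label{orbit}
If $\Sigma(A)$ meets $\CB$, then $\dim I\leq\delta(A)$, and $P(\Sigma(A)\cap\CB)$ lies in one $I$-orbit.
\end{lem}

\begin{proof}
Over a large finite field, the reduction of $A$ and the abelian variety $\bar A$ have isogenous $p$-divisible groups. So they are isogenous, by Tate's theorem at $p$ \cite{WM}. The Lie algebra of $I$ is the $(-1)$-eigenspace of $*$ on $E$. This gives the first claim.

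Let $x,x'\in\Sigma(A)\cap\CB$, and put $f=P(x)$. Take an isogeny between their $p$-divisible groups over a finite extension of $\BQ_p$. Its reduction is defined over a finite field, so it lies in $\End(\bar A)\otimes\BZ_p$, again by \cite{WM}. Hence $P(x')=af$ for some $a\in E^\times$.

Both $f$ and $af$ are Lagrangian, so $a^*af=f$. Choose a square root $b$ of $a^*a$ which is a polynomial in $a^*a$. Then $b^*=b$ and $bf=f$. Thus $ab^{-1}\in I$ and $P(x')=ab^{-1}f$.
\end{proof}

\subsection{Tuples of points}

By Lemma \ref{orbit}, we may assume that $\dim Z+\dim I\leq m-1$. Let $O$ be the Zariski closure of the set of tuples $(a_1f,\dots,a_mf)$, where $f$ is any Lagrangian and $a_i\in I$. Then
\[
\dim Z^m+\dim O\leq m\dim Z+m+m\dim I\leq m^2=\dim X_C^m .
\]
Consider the affinoid space
\[
\CT=\{(x_1,\dots,x_m)\in(\CB\cap Z)^m:\ (P(x_1),\dots,P(x_m))\in O\}.
\]
It does not depend on $A$, and it contains $(\Sigma(A)\cap\CB\cap Z)^m$ for every $A$.

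The space $\CT$ has finitely many irreducible components. Choose a point on one of them. By \ref{permap}, the completed local ring of $\CT$ at this point is a completed local ring of the complex analytic space $O\cap\unif^{-1}(Z^m)$, after linear identifications in the $m$ factors. By Theorem \ref{MPT}, the complex germ maps into a finite union of proper weakly special subvarieties. A function vanishing on this union is nilpotent in the completed local ring, so it vanishes on the chosen component. Therefore $\CT$ lies in finitely many proper weakly special subvarieties $S_j\subset X_C^m$.

The connected monodromy group of $S_j$ is a proper subgroup of $\Sp_{2g}^m$. The Lie algebra of $\Sp_{2g}$ is simple, so Goursat's lemma leaves two cases.
\begin{itemize}
\item[(a)] The projection of $S_j$ to some factor lies in a proper weakly special subvariety $S_j'\subset X_C$.
\item[(b)] The projection of $S_j$ to some pair of factors lies in a subvariety of $X_C^2$ uniformized by the graph of an automorphism of $\BH_g$. This is a correspondence with finite fibers, of bounded size, over both factors.
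\end{itemize}
Since $Z$ is Hodge generic of positive dimension, it lies in none of the $S_j'$. Let $Z^0$ be the complement in $Z$ of $Z^\ws$ and of the $S_j'$.

Join two distinct points of $Z^0$ if they are related, in either order, by one of the correspondences in (b). In this graph every vertex has degree at most some $b$, which does not depend on $A$. Any $m$ distinct points of $\Sigma(A)\cap\CB\cap Z^0$ form a point of some $S_j$ of type (b), so two of them are joined. A maximal set of pairwise unjoined points therefore has at most $m-1$ elements, and every other point is joined to one of these. Hence
\[
\#\bigl(\Sigma(A)\cap\CB\cap Z^0\bigr)\leq(m-1)(b+1).
\]
This proves Theorem \ref{uniform}. \qed

\end{document}
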